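# Compact Kähler manifolds with holomorphic Cartan connections

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the global structure of compact Kähler manifolds which carry a holomorphic Cartan connection, with no assumption on the model or on the curvature. Such a manifold is a bundle of flag varieties over a manifold with semiample canonical bundle, and a finite étale cover of the latter is a smooth family of complex tori over a canonically polarized manifold. Those of general type are the compact quotients of bounded symmetric domains, and those with finite fundamental group are flag varieties with their flat geometry. The fibration comes from a complete description of the compact Kähler manifolds without rational curves whose tangent bundle is a quotient of a bundle with a holomorphic connection.

The prolongation procedure of [Čap, Slovák, Souček, 95] equips almost Hermitian symmetric structures, with or without torsion, with normal Cartan connections. For a complex Lie algebra it turns holomorphic structures into holomorphic Cartan connections, and these exist only on very special compact manifolds. The problem of describing the Kähler ones goes back to [Kobayashi, Ochiai, 81]. We treat it here for all holomorphic Cartan connections at once.

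By [Biswas, McKay, 16], a compact Kähler manifold with a holomorphic Cartan connection is a bundle of flag varieties over a manifold $M$ of the same kind which contains no rational curve. We prove the following about $M$, see 3.5.

1. The canonical bundle of $M$ is semiample, and a finite étale cover of $M$ is a smooth family of complex tori over a projective manifold with ample canonical bundle.
2. If $M$ is of general type, it is a quotient of a bounded symmetric domain.

As a consequence we settle, for Kähler manifolds and all models, the conjecture on simply connected manifolds discussed in [Biswas, Dumitrescu, McKay, 19], see 3.6. No case of the abundance conjecture is assumed.

The first statement uses only that $TM$ is a quotient of a bundle with a holomorphic connection. In this larger class we obtain a necessary and sufficient condition, see 2.9. For Cartan connections in intermediate Kodaira dimension, we do not decide which of the families described there actually occur.

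Earlier results restrict the canonical class, the curvature or the model. Kähler–Einstein manifolds are treated in [Kobayashi, Ochiai, 81], and vanishing first Chern class in [Biswas, McKay, 10]. Flat geometries on projective manifolds are studied in [Jahnke, Radloff, 15a, 15b] and [Biswas, McKay, 24]. For parabolic geometries on projective manifolds, structure theorems of the above shape are given in [McKay, 25].

In the flat case one can use the holonomy of the developing map. We replace it by the monodromy of the local Killing fields, and we use curvature invariants in the directions transverse to these fields. Both objects come from [Gromov, 88], see also [Dumitrescu, 10]. The new point is that together they define a fibration whose fibres are tori and whose base is controlled by its canonical bundle.

## 1. Killing fields and curvature invariants

**1.1. Anchored connections.** Manifolds are complex and connected, and $n=\dim M$. Bundles, maps and connections are holomorphic, and connections need not be flat. A Zariski open set is the complement of a proper analytic subset. A *family of tori* is a proper submersion whose fibres are complex tori. A point counts as a torus, and no section is assumed.

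We use two standard facts. A coherent sheaf with a connection is locally free. On a compact Kähler manifold, the real characteristic classes of positive degree of a bundle with a connection vanish, see [Atiyah, 57].

An *anchored connection* on $M$ is a vector bundle $A$ with a connection $\nabla$ and a surjective bundle map $\Pi\colon A\to TM$. A bundle with a connection on $\mathbb{CP}^1$ is trivial, so all rational curves in such an $M$ are free.

Let $G$ be any complex Lie group and $B$ a closed complex subgroup with $G/B$ connected. A Cartan connection $\omega\in\Omega^1(P,\mathfrak g)$ on a principal $B$-bundle $P\to M$ extends to a principal connection on $P\times_BG$. It therefore defines an anchored connection
$$A=P\times_B\mathfrak g\longrightarrow P\times_B(\mathfrak g/\mathfrak b)=TM .$$

**1.2. Killing fields.** Put $J_0=TM$ and $J_{r+1}=J^1J_r$. Define bundle maps $\epsilon_r\colon A\to J_r$ by $\epsilon_0=\Pi$ and
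$$\epsilon_{r+1}(s)=j^1(\epsilon_rs)-(\operatorname{id}\otimes\epsilon_r)\nabla s .$$
Their kernels form a decreasing sequence of saturated subsheaves. The sequence stabilizes at a $\nabla$-invariant subsheaf of $\ker\Pi$, and the quotient of $A$ by this subsheaf is again an anchored connection. So we may and shall assume that some $\epsilon=\epsilon_r$ is generically injective.

A local automorphism of $(A,\nabla,\Pi)$ commutes with $\epsilon$, so it is determined by the underlying local biholomorphism of $M$. The local vector fields whose flows lift to automorphisms are called *Killing fields*. We write $\mathfrak K$ for their sheaf.

**1.3. A parallelism.** Let $N$ be the rank of $A$. Fix a subspace $U\subset\mathbb C^N$ of codimension $n$, with stabilizer $H\subset GL(N,\mathbb C)$. The frames of $A$ which map $U$ onto $\ker\Pi$ form a principal $H$-bundle $\mathcal F\to M$. It carries the connection form $\gamma$ of $\nabla$ and a soldering form $\theta$ with values in $\mathbb C^N/U$.

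Choose a linear complement to $\mathfrak h$ in $\mathfrak{gl}(N)$ and decompose $\gamma=\gamma_{\mathfrak h}+\beta(\theta)$ accordingly. Then $\eta=(\theta,\gamma_{\mathfrak h})$ is an absolute parallelism on $\mathcal F$, and $\beta$ is an equivariant function with values in $\operatorname{Hom}(\mathbb C^N/U,\mathfrak{gl}(N)/\mathfrak h)$. The principal action satisfies
$$(r^h)^*\eta=C(h,\beta)\,\eta .\tag{1}$$
Here $C$ is block triangular, with diagonal blocks depending only on $h$. The entries of $C$ and $C^{-1}$ are regular in $h$ and polynomial in $\beta$.

**Lemma.** *(1) The sheaf $\mathfrak K$ is a local system of finite dimensional vector spaces.*

*(2) There is an equivariant map $\varphi$ from $\mathcal F$ to a finite dimensional algebraic $H$-module, invariant under all local automorphisms, such that $\ker T\varphi$ is spanned by lifts of Killing fields on a dense open set.*

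*Proof.* Let $X_a$ be the frame dual to $\eta$, and write $[X_a,X_b]=\sum c_{ab}^eX_e$. Define a linear connection on $T\mathcal F$ by $D_{X_a}\zeta=[X_a,\zeta]$. Its parallel fields are those which preserve $\eta$. They commute with the fundamental vector fields, since these are $\eta$-constant. Hence the germs of lifts of Killing fields are exactly the parallel germs which annihilate $\beta$. Parallel germs of a holomorphic connection continue along every path, and $\zeta\beta=0$ persists by analyticity. This proves (1).

Let $\mathcal R$ be the smallest algebra of functions which contains the $c_{ab}^e$ and the components of $\beta$, and is stable under all $X_a$. Its elements are invariant under local automorphisms.

Consider the functions $\psi$ for which $\psi(uh)$ is a finite sum $\sum a_i(h)\psi_i(u)$ with $a_i\in\mathbb C[H]$ and $\psi_i\in\mathcal R$. They form an algebra containing the components of $\beta$. By formula (1) and its exterior derivative, this algebra is stable under the $X_a$ and contains the $c_{ab}^e$. So $\mathcal R$ is a union of finite dimensional algebraic $H$-modules. Choose one whose differentials have the maximal generic rank, and let $\varphi$ be the evaluation map to its dual.

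Where this rank is attained, $\ker T\varphi$ consists of the vectors annihilating all of $\mathcal R$. It is therefore preserved by $D$. The curvature of $D$ maps $(X_a,X_b,\zeta)$ to $-\sum\zeta(c_{ab}^e)X_e$, so it vanishes on $\ker T\varphi$. Thus $\ker T\varphi$ is spanned by parallel fields which annihilate $\beta$. ∎

**1.4. Proposition.** *There are a bundle $W$ with a connection, an integer $m\ge0$ and sections $s_0\ne0,s_1,\dots,s_q$ of $W\otimes K_M^{-m}$ with the following properties.*

1. *Local automorphisms act on $W$, and they preserve its connection and the $s_i$.*
2. *We have $s_i=f_is_0$ for meromorphic functions $f_i$.*
3. *At a general point, the Killing fields span the kernel of the differential of*
$$f=(1:f_1:\dots:f_q)\colon M\dashrightarrow\mathbb{CP}^q .$$

*Proof.* The Zariski closure $Z$ of $\varphi(\mathcal F)$ is an irreducible affine $H$-variety. By Rosenlicht's theorem there are invariant rational functions $\psi_1,\dots,\psi_q$ on $Z$ whose general level sets are the orbits. Put $f_i=\psi_i\circ\varphi$. At a general point of $\mathcal F$, the common kernel of the $df_i$ is the sum of $\ker T\varphi$ and the vertical space. This gives (3).

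The common denominators of the $\psi_i$ form a nonzero $H$-stable ideal in $\mathbb C[Z]$. Let $\mathbb S^*$ be a nonzero finite dimensional submodule of this ideal. The formulae
$$s_0(u)(a)=a(\varphi(u)),\qquad s_i(u)(a)=(a\psi_i)(\varphi(u)),\qquad a\in\mathbb S^*,$$
define invariant sections of $\mathcal F\times_H\mathbb S$ which satisfy (2).

The character $(\det U)^{-1}$ defines the ample generator on the Grassmannian $GL(N,\mathbb C)/H$. For large $m$, the homogeneous bundle defined by $\mathbb S^*\otimes(\det U)^{-m}$ is therefore globally generated. Dually, $\mathbb S\otimes(\det U)^m$ embeds into a finite dimensional $GL(N,\mathbb C)$-module. The bundle $W'$ associated to this module inherits a connection from $A$. Since $\det\ker\Pi=\det A\otimes K_M$, we can take $W=W'\otimes(\det A)^{-m}$. ∎

## 2. The fibration by tori

In 2.1–2.7, $M$ is a compact Kähler manifold with an anchored connection and without rational curves. We fix a Kähler form $\varpi$.

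**2.1. The monodromy.** Consider the monodromy representation of $\mathfrak K$. After a finite étale cover, the Zariski closure of its image is connected. By Selberg's lemma we may also assume that the induced representation $\bar\rho$ in the quotient of this closure by its radical has torsion free image.

We use [Campana, Claudon, Eyssidieux, 15, Théorème 1], which builds on work of Zuo. It applies to any representation $\bar\rho$ of the fundamental group of a compact Kähler manifold with torsion free, Zariski dense image in a semisimple group. It provides a holomorphic surjection
$$\operatorname{sh}\colon M\to S$$
onto a normal projective variety of general type, possibly a point. A compact connected space $F\to M$ is contracted by $\operatorname{sh}$ if and only if $\bar\rho(\pi_1F)$ is finite.

In particular, the monodromy of $\mathfrak K$ along such an $F$ lies in a connected solvable group. By the Lie–Kolchin theorem, $\mathfrak K\otimes\mathcal O_F$ then has a filtration whose quotients are flat line bundles.

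**2.2. Proposition.** *There are a Zariski open set $M^1\subset M$ and a proper submersion $g\colon M^1\to Y^1$ whose fibres are components of fibres of $(f,\operatorname{sh})$. These fibres are finite étale quotients of tori.*

*Proof.* Let $k$ be the generic rank of the evaluation $\mathfrak K\otimes\mathcal O\to TM$. Let $M^0$ be the Zariski open set on which this rank is $k$ and $f$ is holomorphic of rank $n-k$. It is invariant under the local Killing flows.

Let $O$ be a component of a fibre of $f|_{M^0}$. Its closure $\bar O$ is an irreducible analytic subset of $M$, invariant under the same flows. Let $\nu\colon\tilde O\to\bar O$ be the functorial resolution of singularities, see [Kollár, 07] and [Włodarczyk, 09]. It is an isomorphism over $O$, the manifold $\tilde O$ is compact Kähler, and by functoriality the Killing fields lift to $\tilde O$.

The set on which the lifted fields span $T\tilde O$ is Zariski open and hence connected. So it is a single orbit of the local flows. It contains the invariant set $\nu^{-1}(O)$, and therefore equals it.

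Let $F$ be a component of a general fibre of $\operatorname{sh}\circ\nu$. It is smooth, has trivial normal bundle, and meets $\nu^{-1}(O)$. We claim that $F\subset\nu^{-1}(O)$ and that $F$ is a torus quotient. We may assume $\dim F>0$.

Since $M$ has no rational curves, $F$ is not uniruled. A compact Kähler manifold which is not uniruled has pseudoeffective canonical bundle, by [Ou, 25, Theorem 1.1]. Now consider the nonzero map
$$\Lambda^k\mathfrak K\otimes\mathcal O_F\longrightarrow\Lambda^kT\tilde O|_F=K_F^{-1}.$$
By 2.1 its source is filtered with flat line bundles as quotients. The first step on which the map is nonzero gives a nonzero map from a flat line bundle to $K_F^{-1}$. Its zero divisor has class $-c_1(K_F)$. As $K_F$ is pseudoeffective, this divisor is empty and $c_1(F)=0$.

Thus the Killing fields span $T\tilde O$ along all of $F$, which means $F\subset\nu^{-1}(O)$. Moreover, $T\tilde O|_F$ is a quotient of the nef bundle $\mathfrak K\otimes\mathcal O_F$ and has $c_1=0$. All its Chern classes vanish by [Demailly, Peternell, Schneider, 94]. Hence $c_1(F)=c_2(F)=0$, and $F$ is a torus quotient by Yau's theorem. This proves the claim.

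Resolve the indeterminacy of $(f,\operatorname{sh})$ by a modification $\hat M\to M$ which is an isomorphism over $M^0$. Let $g\colon\hat M\to\hat Y$ be the Stein factorization. Choose $x\in M^0$ on a general fibre of $g$, and move it slightly inside its set $O$ so that it lies on one of the manifolds $F$ above. Near $x$, the fibre $g^{-1}(g(x))$ coincides with $F$. Both are compact connected submanifolds, so they are equal.

This fibre thus lies in $M^0$. By properness, the same holds for all fibres over a Zariski open set $Y^1$ of regular values. They all have $c_1=c_2=0$. ∎

**2.3. Translations.** Let $d$ be the dimension of the fibres of $g$. If $d=0$, we put $Y=M$ and continue with 2.6.

By Bieberbach's theorem, the translations form a characteristic lattice in the fundamental group of each fibre. These lattices define a local system $\Lambda$ on $M^1$. Over a small ball $D\subset Y^1$, there is a finite étale cover of $g^{-1}(D)$ of the form
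$$X=(D\times\mathbb C^d)/\Lambda,\qquad \lambda\cdot(y,z)=(y,z+\lambda(y)),$$
with holomorphic functions $\lambda(y)$. We identify $\lambda$ with the vector field $\lambda(y)\partial_z$. So $\mathbb V=\Lambda\otimes\mathbb R$ becomes a local system of commuting holomorphic vector fields on $M^1$. The compact group $\mathbb T=\mathbb V/\Lambda$ acts on $X$, simply transitively on each fibre.

For a single torus, the next statement is related to [Biswas, Dumitrescu, 18].

**Lemma.** *The elements of $\mathbb V$ are Killing fields.*

*Proof.* Call an equivariant bundle on a fibre $F$ of $X$ *unipotent* if it has an invariant filtration whose quotients are trivial bundles with trivial action. This class contains $TX|_F$. It is closed under duals, tensor products, extensions and invariant subbundles, so it contains $J_r|_F$. The compact group $\mathbb T$ acts unipotently, and hence trivially, on the holomorphic sections of a unipotent bundle.

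By analytic continuation it suffices to treat one ball $D$. We choose it so that $\epsilon$ is generically injective on each fibre. Then $\Lambda^N\epsilon$ is a nonzero map from $\det A|_F$ to a unipotent bundle, so $\det A|_F$ has a nonzero map to $\mathcal O_F$. Since $c_1(A)=0$, this line bundle is trivial.

So $\Lambda^N\epsilon$ is a nonzero section of $\Lambda^NJ_r|_F$. It is invariant, and thus nowhere zero. Hence $\epsilon(A)$ is an invariant subbundle of $J_r$ over $X$. This lifts the action of $\mathbb T$ to $A$, compatibly with $\Pi$, and $A|_F$ is unipotent.

For $t\in\mathbb T$, the difference $t^*\nabla-\nabla$ is a section of $T^*X\otimes\operatorname{End}A$, so it is invariant. Therefore $t\mapsto t^*\nabla-\nabla$ is a continuous homomorphism from a compact group to a vector space, and it vanishes. ∎

The map $\pi_1M^1\to\pi_1M$ is surjective. By Lemma 1.3, $\Lambda$ and $\mathbb V$ therefore extend to local systems of commuting Killing fields on all of $M$. We regard $\mathbb V$ as a real vector space of vector fields on the universal cover $\tilde M$.

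**2.4. Lemma.** *The fields in $\mathbb V$ are complete. The resulting action $v\mapsto\tau_v$ on $\tilde M$ is locally free with complex orbits, and $\Lambda$ acts by deck transformations.*

*Proof.* The class of $\varpi$ on the fibre tori defines a $\pi_1M$-invariant symplectic form $Q$ on $\mathbb V$. At each point $x$ over $M^1$, evaluation gives $\mathbb V$ a complex structure $I_x$ compatible with $Q$. This is a holomorphic equivariant map to the Siegel space, which is a bounded convex domain. By the Riemann extension theorem and the maximum principle, it extends to a map from $\tilde M$ to the Siegel space. The extension is constant along the flow lines of $\mathbb V$.

The norms $\|v\|_x^2=Q(v,I_xv)$ form a continuous metric on a flat bundle over the compact manifold $M$. So $|v(x)|\le C\|v\|_x$ for some constant $C$. Every flow line thus has bounded speed, and the fields are complete.

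For $\lambda\in\Lambda$, the map $\tau_\lambda$ covers the identity over $M^1$, and hence everywhere. So each $x\in\tilde M$ has an orbit map $o_x\colon\mathbb T\to M$. These maps are homotopic, so $\int_{\mathbb T}o_x^*\varpi^d$ is a nonzero constant. Thus $o_x$ is an immersion at some point, and then at every point by homogeneity. The tangent spaces of the orbits are complex by continuity. ∎

These tangent spaces form a holomorphic subbundle $V\subset TM$ of rank $d$.

**2.5. The quotient.** Average $\varpi$ over $\mathbb T$. The new Kähler form descends to $M$, because $\pi_1M$ normalizes the action, and we call it $\varpi$ again. For $v,w\in\mathbb V$, the form $i_v\varpi$ is closed, and $\varpi(v,w)$ is the constant $Q(v,w)$. So there is a smooth map $u\colon\tilde M\to\mathbb V$ with $Q(v,du)=i_v\varpi$. It satisfies
$$u\circ\tau_v=u+v,\qquad u\circ\delta=\rho(\delta)u+b(\delta),\qquad \delta\in\pi_1M,\tag{2}$$
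where $\rho$ is the monodromy of $\mathbb V$ and $b$ is a cocycle with $b(\lambda)=\lambda$ for $\lambda\in\Lambda$.

The kernel of $du$ is the orthogonal complement of $V$. Hence $\tilde Y=u^{-1}(0)$ is a complex submanifold. The action gives a diffeomorphism $\tilde Y\times\mathbb V\to\tilde M$, and the projection $\tilde M\to\tilde Y$ is holomorphic. By (2), the maps
$$\delta^\sharp=\tau_{-b(\delta)}\circ\delta$$
define an action of $\Gamma=\pi_1M/\Lambda$ on $\tilde M$ which preserves $\tilde Y$. It is an action by automorphisms of the anchored connection.

The original action of $\Gamma$ on $\tilde M/\Lambda=\tilde Y\times\mathbb T$ is free and properly discontinuous. It is the product of $\delta^\sharp$ on $\tilde Y$ and an affine action on $\mathbb T$. So $\Gamma$ acts properly discontinuously on $\tilde Y$, and the finite stabilizers inject into $GL(\Lambda)\ltimes\mathbb T$.

Let $\Sigma\subset\mathbb R$ be the subgroup generated by $1$ and the coordinates of $b(\delta)$ in a basis of $\Lambda$, where $\delta$ runs through finitely many generators. The affine image of $\Gamma$ lies in
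$$GL(\Lambda)\ltimes\bigl(\Lambda\otimes(\Sigma/\mathbb Z)\bigr).$$
This group has a torsion free subgroup of finite index, since $GL(\Lambda)$ has one and $\Sigma/\mathbb Z$ is finitely generated. Its preimage in $\Gamma$ acts freely on $\tilde Y$. After the corresponding finite étale cover, we obtain a family of tori
$$p\colon M\to Y=\tilde Y/\Gamma .$$

The base is Kähler, because $\varpi|_{\tilde Y}$ is invariant.

**2.6. Slopes.** The next step uses a standard estimate for bundles with connections. Slopes are taken with respect to a movable curve class $\alpha$. Harder–Narasimhan filtrations exist for these slopes, and $\mu_{\max}$ is additive on tensor products, see [Greb, Kebekus, Peternell, 16].

**Lemma.** *Let $Y$ be a projective manifold with $K_Y$ pseudoeffective, and let $W$ be a bundle with a connection on $Y$. Then*
$$\mu_{\max}(T^*Y)\le K_Y\cdot\alpha,\qquad \mu_{\max}(W)\le\operatorname{rk}W\;K_Y\cdot\alpha .$$

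*Proof.* By [Campana, Păun, 19], all torsion free quotients of $T^*Y$ have pseudoeffective determinant. This gives the first inequality.

Since $W$ has degree zero, each proper step $W'$ of its Harder–Narasimhan filtration has positive degree. So $W'$ is not preserved by the connection, and there is a nonzero linear map $W'\to(W/W')\otimes T^*Y$. Consecutive slopes of $W$ therefore differ by at most $K_Y\cdot\alpha$. The smallest slope is at most zero, and the second inequality follows. ∎

**2.7. The base.** The maps $f$ and $\operatorname{sh}$ descend to $Y$, and $(f,\operatorname{sh})$ is generically finite there. So $Y$ is Moishezon and Kähler, hence projective. A rational curve in $Y$ would lift to $\tilde Y\subset\tilde M$, so there is none. By Mori's theorem, $K_Y$ is nef. We now show that $K_Y$ is ample, assuming $\dim Y>0$.

Restrict the bundles $A$, $W$ and $V$ to $\tilde Y$ and divide by the action $\delta^\sharp$. This gives bundles $A_Y$ and $W_Y$ with connections, a bundle $V_Y$ with $p^*V_Y=V$, and a surjection $A_Y\to TY\oplus V_Y$. The bundle $E=V_Y^*$ is the Hodge bundle of a real polarized variation of weight one, so $\det E$ is nef by Griffiths' curvature formula. We have
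$$K_M=p^*(K_Y\otimes\det E).\tag{3}$$

The sections $s_i$ of 1.4 are invariant. They descend to sections of $W_Y\otimes(K_Y\otimes\det E)^{-m}$ with $s_0\neq0$. Let $L_1$ be the saturation of the rank one subsheaf which they generate. It is a line bundle with sections defining $f$. By 2.6,
$$L_1\cdot\alpha\le\operatorname{rk}W\;K_Y\cdot\alpha$$
for every movable class $\alpha$.

Let $L_2\subset\Lambda^{\dim S}T^*Y$ be the saturated pullback of the canonical bundle of a resolution of $S$. Again by 2.6,
$$L_2\cdot\alpha\le\dim S\;K_Y\cdot\alpha .$$
Since $S$ is of general type, some power $L_2^e$ has sections defining a map birationally equivalent to $\operatorname{sh}$. Thus $L=L_1\otimes L_2^e$ is big.

There is a constant $c>0$ such that $cK_Y-L$ is nonnegative on all movable classes. This class is pseudoeffective by [Boucksom, Demailly, Păun, Peternell, 13], so $K_Y$ is big. A nef and big canonical bundle is ample in the absence of rational curves, by the base point free theorem and [Kawamata, 91].

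By (3), $K_M$ is the pullback of an ample bundle on $Y$. Finally, the surjection $A_Y\to TY$ exhibits $K_Y$ as a subbundle of $\Lambda^{\dim Y}A_Y^*$, which has a connection.

**2.8. The converse.** No further condition on the family is needed.

**Proposition.** *Let $p\colon M\to Y$ be a family of tori with $M$ compact Kähler and $Y$ projective. Suppose some ample line bundle $L$ on $Y$ is a subbundle of a bundle $W$ with a connection. Then $M$ carries an anchored connection.*

*Proof.* The translations along the fibres act on $\tilde M$, so the construction of $\rho$ and $b$ in 2.5 applies. Let $\Phi$ be the flat bundle on $M$ defined by the representation
$$\delta\cdot(v,c)=(\rho(\delta)v+c\,b(\delta),\,c)$$
on $\mathbb V_{\mathbb C}\oplus\mathbb C$.

Over a ball $D\subset Y$, write $p^{-1}(D)=(D\times\mathbb C^d)/\Lambda$. For a vector field $\xi$ on $D$, put
$$h_\xi(v,c)=c\,\xi+(\xi v)(y)\,\partial_z .$$
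The translation by $\lambda$ maps $\xi$ to $\xi+(\xi\lambda)\partial_z$ and $(v,c)$ to $(v+c\lambda,c)$. So $h_\xi$ descends to a bundle map $\Phi\to TM$ over $p^{-1}(D)$. The images of these maps and of the maps $(v,c)\mapsto c\,\partial_{z_a}$ span $TM$. Hence the evaluation
$$p^*p_*\mathcal Hom(\Phi,TM)\otimes\Phi\to TM$$
is surjective.

For large $e$, the coherent sheaf $p_*\mathcal Hom(\Phi,TM)\otimes L^e$ is globally generated. So $TM$ is a quotient of a sum of copies of $p^*L^{-e}\otimes\Phi$. The latter is a quotient of $p^*(W^*)^{\otimes e}\otimes\Phi$, which has a connection. ∎

For example, the proposition applies to every Kähler family of tori over a submanifold of a compact quotient of a bounded symmetric domain.

**2.9. Theorem.** *For a compact Kähler manifold $M$ the following are equivalent.*

1. *$M$ contains no rational curve, and $TM$ is a quotient of a holomorphic vector bundle with a holomorphic connection.*
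2. *A finite étale cover of $M$ is a family of tori over a projective manifold $Y$ whose canonical bundle is ample and is a subbundle of a holomorphic vector bundle with a holomorphic connection.*

*In this case $K_M$ is semiample and $\kappa(M)=\dim Y$.*

*Proof.* We proved in 2.1–2.7 that (1) implies (2). The last assertion follows from (3), since semiampleness and Kodaira dimension are unchanged by finite étale covers.

Assume (2), and let $\pi\colon M'\to M$ be the cover. The trivial bundle on $\mathbb{CP}^1$ has no ample subbundle, so $Y$ contains no rational curve. Then neither does $M$. By 2.8 there is an anchored connection $A'\to TM'$. The bundle $\pi_*A'$ has a connection, and it maps onto $\pi_*TM'$, which maps onto $TM$ by the trace. ∎

## 3. Cartan connections

In 3.1–3.3, $M$ is a compact manifold of dimension $n>0$ with ample canonical bundle, and $(P,\omega)$ is a Cartan geometry of type $(G,B)$ on $M$. We show that the inequality $K_M^n>0$ forces the model to be Hermitian symmetric.

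**3.1.** Let $\chi\colon\mathfrak b\to\mathbb C$ be the trace of the action on $\mathfrak g/\mathfrak b$.

**Lemma.** *If $\chi$ extends to a $B$-invariant linear form on a $B$-stable subspace $\mathfrak q$ with $\mathfrak b\subset\mathfrak q\subset\mathfrak g$, then $\mathfrak q=\mathfrak b$.*

*Proof.* The form $\omega$ identifies the Atiyah sequence of $P$ with
$$0\to P\times_B\mathfrak b\to P\times_B\mathfrak g\to TM\to0 .$$
The push-out by $\chi$ is the Atiyah sequence of $K_M^{-1}$. The extension of $\chi$ splits it over the subbundle $T'=P\times_B(\mathfrak q/\mathfrak b)$. So $c_1(M)\in H^1(M,T^*M)$ comes from $H^1(M,(TM/T')^*)$. If $T'\ne0$, then $\Lambda^n(TM/T')^*=0$ and hence $c_1(M)^n=0$, a contradiction. ∎

**3.2. The model is a flag variety.** We apply the lemma three times.

Let $\mathfrak r$ be the radical of $\mathfrak g$. The ideal $\mathfrak n=[\mathfrak g,\mathfrak r]$ consists of $\operatorname{ad}$-nilpotent elements, so $\chi$ vanishes on $\mathfrak b\cap\mathfrak n$. Extending $\chi$ by zero to $\mathfrak b+\mathfrak n$, we get $\mathfrak n\subset\mathfrak b$.

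Next, the trace on $\mathfrak g/\mathfrak b$ is defined on the normalizer of $\mathfrak b$. So $\mathfrak b$ is its own normalizer. Since $[\mathfrak r,\mathfrak b]\subset\mathfrak n\subset\mathfrak b$, this gives $\mathfrak r\subset\mathfrak b$.

Divide $\mathfrak g$ and $\mathfrak b$ by the largest ideal of $\mathfrak g$ contained in $\mathfrak b$. Then $\mathfrak g$ is semisimple, and $\mathfrak b$ is the Lie algebra of the algebraic group $\operatorname{Aut}(\mathfrak g,\mathfrak b)$. We extend $P$ and $\omega$ to this structure group and pass to a finite étale cover. So we may assume that $G$ is semisimple and $B$ is a connected algebraic subgroup.

Let $\hat B$ be minimal among the parabolic subgroups containing $B$, where $\hat B=G$ is allowed. Let $L$ be its Levi quotient. The image $\bar B\subset L$ of $B$ lies in no proper parabolic subgroup. By the Borel–Tits theorem, $\bar B$ is reductive. Its connected centre is central in $L$, since otherwise its centralizer would be a proper Levi subgroup containing $\bar B$.

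Hence every character of $\bar{\mathfrak b}$ extends to $\mathfrak l$. The form $\chi$ vanishes on nilpotent elements, so it descends to $\bar{\mathfrak b}$. It therefore extends to a character of $\hat{\mathfrak b}$, and the lemma gives $B=\hat B$.

**3.3. The grading.** The bundle $P\times_BG$ has a connection, so its characteristic classes vanish. By Borel's description of $H^*(G/B,\mathbb C)$, the characteristic homomorphism of $P$ factors through this ring, whose top degree is one dimensional. For a $B$-submodule of $\mathfrak g/\mathfrak b$ of dimension $r$, write $F$ for the associated subbundle of both $TM$ and $T(G/B)$. We obtain the proportionality
$$\frac{c_1(F)\cdot K_M^{n-1}}{K_M^n}=\frac{c_1(F)\cdot K_{G/B}^{n-1}}{K_{G/B}^n}.$$

Both manifolds are Kähler–Einstein, $M$ by the theorem of Aubin and Yau. So $TM$ is semistable with respect to $K_M$, and the left side is at most $-r/n$. Likewise $T(G/B)$ is semistable with respect to $-K_{G/B}$, and the right side is at least $-r/n$.

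Thus equality holds. The orthogonal complement of $F$ in $T(G/B)$ is then holomorphic. It is invariant under a compact real form of $G$, and hence under $G$. So $\mathfrak g/\mathfrak b$ is completely reducible, and the nilradical of $\mathfrak b$ acts trivially on it. This means that
$$\mathfrak g=\mathfrak g_{-1}\oplus\mathfrak g_0\oplus\mathfrak g_1,\qquad\mathfrak b=\mathfrak g_0\oplus\mathfrak g_1 .$$

We have arrived at the type of grading considered in [Čap, Slovák, Souček, 95]. The proof of the next theorem follows the method of [Kobayashi, Ochiai, 81].

**3.4. Theorem.** *A compact complex manifold with ample canonical bundle carries a holomorphic Cartan connection of some type if and only if its universal cover is a bounded symmetric domain.*

*Proof.* Quotients of bounded symmetric domains carry flat Cartan connections, by the Borel embedding.

Conversely, we may assume that $\mathfrak g$ is graded as in 3.3. Identify $T^*M$ with the bundle associated to $\mathfrak g_1$ by the Killing form, and define
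$$\iota\colon T^*M\to T^*M\otimes\operatorname{End}TM,\qquad\iota(\Upsilon)(\xi)=\operatorname{ad}[\xi,\Upsilon].$$
Pairing $[\xi,\Upsilon]$ with the grading element shows that $\operatorname{tr}\circ\,\iota=\frac12\operatorname{id}$.

Local equivariant sections of $P\to P/\exp\mathfrak g_1$ pull the $\mathfrak g_0$-part of $\omega$ back to local connections on $TM$. Two of them differ by $\iota(\Upsilon)$ for a local one-form $\Upsilon$, cf. [Čap, Slovák, Souček, 95, 1.7]. So the Atiyah class $a$ of $TM$ lies in the image of $H^1(M,T^*M)$ under $\iota$. Taking traces gives $a=2\iota(\operatorname{tr}a)$.

Let $R$ be the curvature of the Kähler–Einstein metric, viewed as a $(0,1)$-form with values in $T^*M\otimes\operatorname{End}TM$. It represents $a$, and it is harmonic by the Bianchi identity and the Einstein equation. The holomorphic tensor $\iota$ has as many upper as lower indices, so it is parallel by Bochner's theorem. The Ricci form $\operatorname{tr}R$ is parallel too.

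Thus $2\iota(\operatorname{tr}R)$ is a parallel, hence harmonic, representative of $a$, and it equals $R$. So the metric is locally symmetric with negative Ricci curvature. ∎

**3.5. Theorem.** *Let $M$ be a compact Kähler manifold with a holomorphic Cartan connection of arbitrary type. Then $M$ is a holomorphic fibre bundle, with a flag variety as fibre, over a compact Kähler manifold $M'$ with the following properties.*

1. *The canonical bundle of $M'$ is semiample.*
2. *A finite étale cover of $M'$ is a family of tori over a projective manifold with ample canonical bundle.*
3. *If $M'$ is of general type, it is a quotient of a bounded symmetric domain.*

*Proof.* By [Biswas, McKay, 16, Theorem 2], there is a fibre bundle $M\to M'$ whose fibre is a flag variety, possibly a point. The base is compact Kähler and contains no rational curve. The Cartan connection descends to $M'$, and on each fibre it restricts to the model geometry.

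Now (1) and (2) follow from 1.1 and 2.9. If $M'$ is of general type, the tori are points and $K_{M'}$ is ample, so 3.4 applies. ∎

**3.6. Corollary.** *Let $M$ be a compact Kähler manifold with a holomorphic Cartan connection of type $(G,B)$. Suppose that $\pi_1M$ is finite, or more generally that it has no complex linear representation with infinite image. Then $M=G/B$ is a flag variety with its flat geometry.*

*Proof.* Flag varieties are simply connected, so $\pi_1M=\pi_1M'$. Suppose $\dim M'>0$. If the tori have positive dimension, the affine representation (2) of a finite index subgroup is injective on $\Lambda$. Otherwise, a finite index subgroup is a cocompact lattice in a noncompact adjoint semisimple group. In both cases, induction gives a representation of $\pi_1M$ with infinite image.

So $M'$ is a point, and $M$ is a single fibre with its model geometry. ∎

**3.7. Remark.** The construction of normal Cartan connections rests on an invariant complement to the image of the Spencer differential, see [Čap, Slovák, Souček, 95, 1.3]. Without such an ingredient, a first order structure of finite type does not imply anything like Theorem 3.5.

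Indeed, let $Z$ be any projective manifold. For a sufficiently ample line bundle $L$, there are subbundles
$$S_1=TZ\otimes L^{-1}\subset\mathcal O^{N_1},\qquad S_2=L^{-1}\subset\mathcal O^{N_2}.$$
Let $T$ be a torus of dimension $2N_1+2N_2$. Then
$$T(Z\times T)\cong(S_1\otimes S_2^*)\oplus\mathcal O^{N_1}\oplus\mathcal O^{N_1}\oplus\mathcal O^{N_2}\oplus\mathcal O^{N_2}.$$
This reduces the structure group to the product $H$ of the two parabolic groups which stabilize the subspaces.

An element $\psi$ of the first prolongation of $\mathfrak h$ satisfies $\psi(x)y=\psi(y)x$. If $x$ and $y$ lie in different summands, both sides vanish. Since $\mathfrak h$ acts faithfully on the sum of any four of the five summands, $\psi=0$. So $Z\times T$ carries a holomorphic first order structure with trivial prolongation, for every projective manifold $Z$.
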